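\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}
\usepackage{enumitem}

\newcommand{\fie}{\Bbbk}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\SG}[1]{\mathbb{S}_{#1}}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Env}{\operatorname{Env}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}

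\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{PI exponents in positive characteristic need not be integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Amitsur's conjecture, a theorem of Giambruno and Zaicev in characteristic zero, says that the codimensions of an associative PI algebra grow at an integer exponential rate. We show that it fails over every field of characteristic $p>0$: for each power $q\geq3$ of $p$ there is an algebra of exponent $4\cos^2(\pi/q)$. For $p$ odd, we prove that every unital algebra satisfying the multilinear identities of $2\times2$ matrices has an exponent, and that these numbers, together with $1$, $2$ and $4$, are the only values. The algebras are obtained by semisimplifying a matrix algebra along an automorphism of order $p$, and by a variant of this for elementary abelian $p$-groups.
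\end{abstract}

\thanks{\emph{2020 MSC.} 16R10, 16P90, 18M20, 20G05.}

\maketitle

\section{Introduction}

In this paper $\fie$ is a field of characteristic $p>0$, and algebras are associative and unital. Let $P_n$ be the space of multilinear polynomials in non-commuting variables $x_1,\dots,x_n$. The \emph{$n$-th codimension} $c_n(A)$ of an algebra $A$ is the codimension in $P_n$ of the subspace of identities of $A$. Regev \cite{Re} proved that $c_n(A)$ is exponentially bounded as soon as $A$ satisfies a polynomial identity. When the limit
\[
\exp(A)=\lim_{n\to\infty}c_n(A)^{1/n}
\]
exists, it is called the \emph{exponent} of $A$. We prove that the exponent can be irrational in every positive characteristic, and we determine its values for the algebras that satisfy the identities of $2\times 2$ matrices when $p$ is odd.

\subsection{Amitsur's conjecture}
Amitsur conjectured that the exponent of a PI algebra exists and is an integer. Giambruno and Zaicev \cite{GZ1,GZ2} proved this in characteristic zero, the setting in which the conjecture is usually stated. Gordienko and Janssens \cite{GJ} considered the analogous statement for rings and established it for torsion-free rings. Non-integer exponents are known for Lie algebras \cite{ZM}.

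The proof in characteristic zero uses the semisimplicity of the group algebras of the symmetric groups. It also uses Kemer's theorem that every PI algebra has the same identities as the Grassmann envelope of a finite-dimensional superalgebra. Neither tool is available in characteristic $p$, and we know of no earlier answer for associative algebras in that case. The answer is negative.

\begin{thm}\label{thm:main}
Let $q\geq3$ be a power of $p$ and let $\lambda_q=4\cos^2(\pi/q)$. There are a $\fie$-algebra $A$ satisfying all multilinear identities of $M_2(\fie)$ and constants $C_1,C_2>0$ such that
\[
C_1\,\frac{\lambda_q^n}{n+1}\leq c_n(A)\leq C_2\,\lambda_q^n\qquad\text{for all $n\geq1$.}
\]
In particular, $\exp(A)=\lambda_q$.
\end{thm}

The number $\lambda_q=2+2\cos(2\pi/q)$ has degree $\varphi(q)/2$ over $\mathbb{Q}$, so it is irrational for $q\geq5$. For instance, $\lambda_8=2+\sqrt2$ and $\lambda_5=(3+\sqrt5)/2$. Letting $q$ grow, we obtain:

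\begin{cor}
Amitsur's conjecture is false over every field of positive characteristic. Over such a field the exponents have unbounded degree over $\mathbb{Q}$, and they accumulate at $4$.
\end{cor}

\subsection{Scheme of the proof of Theorem~\ref{thm:main}}
The starting point is the method of Andruskiewitsch, Angiono, Heckenberger, Lentner, Reiher and Vendramin \cite{AAHLRV}. They semisimplify a Nichols algebra in characteristic $p$ along an automorphism of order $p$, and they use the monoidality of this operation to control its dimension. We apply the same operation to a matrix algebra and follow its polynomial identities. There are four steps.
\begin{enumerate}[leftmargin=*,label=\rm{(\roman*)}]
\item Conjugation by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ is an automorphism of order $p$ of $M_2(\fie)$. Semisimplifying along it gives an algebra in the Verlinde category $\Ver_p$. This algebra keeps the multilinear identities of $M_2(\fie)$ and acquires new ones. For $q>p$ we use the group $(\FF_q,+)$ of unipotent matrices and its stable category instead.
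\item A construction modelled on the Grassmann envelope turns an algebra in a symmetric monoidal category into an ordinary algebra with exactly the same multilinear identities.
\item An averaging argument shows that, up to a factor $n+1$, the $n$-th codimension is the dimension of the image of $\fie\SG{n+1}$ in the endomorphism algebra of a tensor power.
\item We estimate this dimension by evaluating the characters of tilting modules for $\SL_2$ at a root of unity.
\end{enumerate}

\subsection{Identities of $2\times2$ matrices}
Our second result says that, for odd $p$, this construction accounts for all non-integer exponents below the matrix algebra.

\begin{thm}\label{thm:spectrum}
Let $p$ be odd, and let $A\neq0$ be a $\fie$-algebra satisfying all multilinear identities of $M_2(\fie)$. Then $\exp(A)$ exists and belongs to
\[
\{1,2,4\}\cup\{4\cos^2(\pi/p^r): r\geq1\}.
\]
Each of these numbers occurs.
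\end{thm}

It follows that three classical identities already produce an irrational exponent. Commutators are left-normed, and the codimensions of a variety are those of its free algebra of countable rank.

\begin{cor}\label{cor:explicit}
Let $p\geq5$. The variety of algebras defined by
\begin{gather*}
\sum_{\sigma\in\SG4}\sgn(\sigma)\,x_{\sigma(1)}x_{\sigma(2)}x_{\sigma(3)}x_{\sigma(4)}=0,\\
\big[[x_1,x_2][x_3,x_4]+[x_3,x_4][x_1,x_2],\,x_5\big]=0,\qquad
\sum_{\sigma\in\SG{p-2}}[y,x_{\sigma(1)},\dots,x_{\sigma(p-2)}]=0
\end{gather*}
has exponent $4\cos^2(\pi/p)$.
\end{cor}

We do not decide whether the exponent exists for every PI algebra in characteristic $p$, and we do not prove an analogue of Theorem~\ref{thm:spectrum} for $p=2$.

\subsection{Earlier work}
Semisimplification is studied in \cite{EO}. It was applied to algebras with a derivation or an automorphism in \cite{Ka,DES}. The quotients of the category of tilting modules that appear below are those from which the higher Verlinde categories are built \cite{BEO}, and their relation to elementary abelian $p$-groups is developed in \cite{CF}. Growth rates of tensor powers, and the role of $2\cos(\pi/q)$, are known from \cite{BS,BEO,CEO}.

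Subvarieties of the variety generated by $M_2(\fie)$ that have no counterpart in characteristic zero are also known. Razmyslov used trace identities of $2\times2$ matrices to construct a non-solvable $(p-2)$-Engel Lie algebra, see \cite{Ra}. Kemer \cite{Ke} described the multilinear parts of the prime subvarieties. We expect our algebras to generate the varieties on Kemer's list, and we claim no novelty for the varieties themselves. Our contribution is the determination of their codimension growth, together with Theorem~\ref{thm:spectrum}.

\section{A symmetric monoidal functor}\label{sec:functor}

Let $E$ be a finite $p$-group and let $\Rep E$ be the category of finite-dimensional $\fie E$-modules. We fix a $\fie$-linear symmetric monoidal functor
\[
F\colon\Rep E\to\cC
\]
to an additive $\fie$-linear symmetric monoidal category. We call $F$ \emph{admissible} if $F(Y)=0$ holds exactly for the projective modules $Y$.

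\begin{exa}\label{exa:semisimplification}
Let $E=C_p$. The indecomposable modules are the Jordan blocks $N_1,\dots,N_p$. The semisimplification functor $\Rep C_p\to\Ver_p$ is symmetric monoidal; see \cite{EO} and \cite[Section 2]{AAHLRV}. It kills $N_p$ and sends $N_1,\dots,N_{p-1}$ to the simple objects $L_1,\dots,L_{p-1}$. Hence it is admissible.
\end{exa}

\begin{exa}\label{exa:stable}
For any $E$, the morphisms that factor through a projective module form a tensor ideal. The quotient functor to the stable category is admissible.
\end{exa}

Let $B$ be a finite-dimensional algebra on which $E$ acts by automorphisms. Each $f\in P_n$ defines a morphism $f_B\colon B^{\ot n}\to B$ in $\Rep E$. The object $\overline B=F(B)$ is an algebra in $\cC$, with multiplication $\mu$ say. Since $\cC$ is symmetric, the power $\overline B{}^{\ot X}$ makes sense for any finite set $X$. Put
\[
\Env_F(B)=\bigoplus_{X\subset\mathbb{N}\text{ finite}}\Hom_\cC\big(\overline B{}^{\ot X},\overline B\big).
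\]
For $a$ and $b$ in the components indexed by $X$ and $Y$, we set
\[
ab=\begin{cases}\mu\circ(a\ot b)\in\Hom_\cC\big(\overline B{}^{\ot (X\sqcup Y)},\overline B\big)&\text{if $X\cap Y=\emptyset$,}\\ 0&\text{otherwise.}\end{cases}
\]
This makes $\Env_F(B)$ an ordinary associative $\fie$-algebra. Its unit is the unit of $\overline B$, placed in the component $X=\emptyset$.

\begin{lem}\label{lem:envelope}
A polynomial $f\in P_n$ is an identity of $\Env_F(B)$ if and only if $F(f_B)=0$. In particular, $\Env_F(B)$ satisfies all multilinear identities of $B$.
\end{lem}

\begin{proof}
Let $a_1,\dots,a_n$ lie in the components $X_1,\dots,X_n$. If two of these sets meet, then every monomial of $f$ vanishes on $a_1,\dots,a_n$. If they are pairwise disjoint, then the naturality of the symmetry gives
\[
f(a_1,\dots,a_n)=F(f_B)\circ(a_1\ot\dots\ot a_n).
\]
Hence $F(f_B)=0$ implies that $f$ is an identity. For the converse, take $X_i=\{i\}$ and $a_i=\id_{\overline B}$.
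\end{proof}

We now specialize to matrix algebras. For $V\in\Rep E$, let $d_N(V)$ be the dimension of the image of the algebra map
\[
\rho_N\colon\fie\SG N\to\End_\cC\big(F(V^{\ot N})\big)
\]
given by the permutations of the tensor factors.

\begin{lem}\label{lem:cycles}
Let $V\in\Rep E$ and $A=\Env_F(\End V)$. For all $n\geq1$,
\[
\frac{d_{n+1}(V)}{n+1}\leq c_n(A)\leq d_{n+1}(V).
\]
\end{lem}

\begin{proof}
Write $B=\End V=V\ot V^*$ and $N=n+1$. Duality gives an isomorphism
\begin{equation}\label{eq:bend}
\Hom(B^{\ot n},B)\simeq\End(V^{\ot N}),\qquad g\mapsto\widehat g,
\end{equation}
characterized by $\tr\big(x_0\,g(x_1,\dots,x_n)\big)=\tr\big(\widehat g\circ(x_0\ot\dots\ot x_n)\big)$. Both this map and its inverse are built from evaluations, coevaluations and symmetries. So for $E$-linear $g$ we have $F(g)=0$ if and only if $F(\widehat g)=0$. Under \eqref{eq:bend}, the $n!$ monomials of $P_n$ correspond to the $n!$ cycles of length $N$ in $\SG N$. By Lemma~\ref{lem:envelope}, $c_n(A)$ is therefore the dimension of the span of the images of the $N$-cycles under $\rho_N$. This gives the upper bound.

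Choose a set $\Sigma\subseteq\SG N$ of $d_N(V)$ permutations with linearly independent images. For every $\tau\in\SG N$, the set $\tau\Sigma$ also has linearly independent images. The proportion of $N$-cycles in $\SG N$ is $1/N$. Hence the number of $N$-cycles in $\tau\Sigma$, averaged over $\tau$, is $d_N(V)/N$. For some $\tau$ it is at least this large.
\end{proof}

\begin{rem}\label{rem:M2}
Take $E$ trivial, $F$ the identity and $V=\fie^2$. Then $d_N(V)$ is the $N$-th Catalan number in every characteristic, by (T1) and (T3) in Section~\ref{sec:proof}. Thus $\exp(M_2(\fie))=4$.
\end{rem}

\section{Characteristic five: a toy example}

Let $p=5$. Let $E=C_5$ act on $V=\fie^2$ through $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and let $F$ be the semisimplification functor. Then $V=N_2$ and $M_2(\fie)=N_1\oplus N_3$. So $M_2(\fie)$ becomes the algebra $L_1\oplus L_3$ in $\Ver_5$.

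We have $L_2\ot L_i=L_{i-1}\oplus L_{i+1}$, where $L_0=L_5=0$. The tensor powers of $L_2$ are therefore
\[
L_2,\qquad L_1\oplus L_3,\qquad 2L_2\oplus L_4,\qquad 2L_1\oplus 3L_3,\qquad 5L_2\oplus3L_4,\qquad\dots
\]
The multiplicities in $L_2^{\ot N}$ are the Fibonacci numbers $\phi_N$ and $\phi_{N-1}$. Thus $\End(L_2^{\ot N})$ has dimension $\phi_N^2+\phi_{N-1}^2=\phi_{2N-1}$. The permutations span this algebra, by \eqref{eq:lower} below. So the Catalan numbers $1,2,5,14,42,\dots$ of Remark~\ref{rem:M2} are replaced by $1,2,5,13,34,\dots$. Lemma~\ref{lem:cycles} gives
\[
\frac{\phi_{2n+1}}{n+1}\leq c_n\big(\Env_F(M_2(\fie))\big)\leq\phi_{2n+1},
\]
and the exponent is the square of the golden ratio.

\section{The proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $q=p^r\geq3$, and assume for now that $\FF_q\subseteq\fie$. Let $G$ be the algebraic group $\SL_2$ over $\fie$ and let $V\simeq V^*$ be its natural module. We write characters as Laurent polynomials in $t$, with $\ch V=t+t^{-1}$, and we set $[m]=(t^m-t^{-m})/(t-t^{-1})$. We use the following standard facts. For (T1) and (T2) see \cite[Chapters II.3 and II.E]{Ja}, and for (T3) see \cite{DP}.
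\begin{enumerate}[leftmargin=*,label=\rm{(T\arabic*)}]
\item The module $V$ is tilting. Tensor products and direct summands of tilting modules are tilting, and the dimension of a Hom space between tilting modules depends only on their characters. For each $i\geq0$ there is a unique indecomposable tilting module $T(i)$ of highest weight $i$, and there are no others. The character of $T(i)$ is a non-empty sum of terms $[j+1]$ with $0\leq j\leq i$.
\item The module $T(q-1)$ is the Steinberg module $\St=\Sym^{q-1}V$.
\item The map $\fie\SG N\to\End_G(V^{\ot N})$ is surjective for all $N$.
\end{enumerate}

Put $u(a)=\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$. On a $G$-module we have $u(a)=\sum_{j\geq0}a^je^{(j)}$, where the divided power $e^{(j)}$ raises weights by $2j$. Let
\[
E=\{u(a):a\in\FF_q\},\qquad \nu=\sum_{a\in\FF_q}u(a)\in\fie E,\qquad \zeta=e^{\pi\sqrt{-1}/q}.
\]

\begin{lem}\label{lem:tilting}
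\begin{enumerate}[leftmargin=*,label=\rm{(\arabic*)}]
\item If all weights of a $G$-module $Y$ lie between $-(q-2)$ and $q-2$, then $\nu Y=0$.
\item If $i\leq q-2$, then $T(i)$ is not projective over $E$, and $\ch T(i)(\zeta)>0$.
\item If $i\geq q-1$, then $T(i)$ is projective over $E$, and $\ch T(i)(\zeta)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The operator $e^{(j)}$ vanishes on $Y$ for $j>q-2$, and $\sum_{a\in\FF_q}a^j=0$ for $0\leq j\leq q-2$.

(2) Projective $\fie E$-modules are free, and $\nu$ does not annihilate a non-zero free module. So the first claim follows from (1). For $j\leq q-2$, the value of $[j+1]$ at $\zeta$ is $\sin((j+1)\pi/q)/\sin(\pi/q)>0$. The second claim now follows from (T1).

(3) The module $Y=\St\ot V^{\ot(i-q+1)}$ is tilting of highest weight $i$, so it has $T(i)$ as a direct summand. Choose a weight basis $x,y$ of $V$ with $u(a)y=y+ax$. Since $\binom{q-1}{j}\equiv(-1)^j$ modulo $p$,
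\[
u(a)\,y^{q-1}=\sum_{j=0}^{q-1}(-a)^jx^jy^{q-1-j}.
\]
By the Vandermonde determinant, these $q$ vectors form a basis of $\St$. Hence $\St$, $Y$ and $T(i)$ are free over $\fie E$.

The same formula shows that $\St$ is free of rank one over the local graded Hopf algebra $\mathfrak u$ spanned by $e^{(0)},\dots,e^{(q-1)}$. So $Y$ and $T(i)$ are graded free $\mathfrak u$-modules. Thus $\ch T(i)$ is divisible by $1+t^2+\dots+t^{2q-2}$, which vanishes at $\zeta$.
\end{proof}

We restrict $G$-modules to $E$ and apply an admissible functor $F$. For $q=p$ we take the semisimplification of Example~\ref{exa:semisimplification}, and for $q>p$ the functor of Example~\ref{exa:stable}. Define
\[
A_q=\Env_F(\End V).
\]
Let $\cJ_r$ be the collection of morphisms between tilting modules that factor through a direct sum of modules $T(i)$ with $i\geq p^r-1$. By Lemma~\ref{lem:tilting}(3), $F$ kills $\cJ_r$. Put
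\[
b_N=\dim\End_G(V^{\ot N})/\cJ_r.
\]

\begin{pro}\label{pro:growth}
There are constants $C,C'>0$ such that
\[
C\lambda_q^N\leq d_N(V)\leq b_N\leq C'\lambda_q^N\qquad\text{for all $N\geq1$.}
\]
\end{pro}

\begin{proof}
Write $V^{\ot N}=\bigoplus_iT(i)^{\oplus m_i}$ and $s_N=\sum_{i\leq q-2}m_i$. We evaluate the characters at $\zeta$. By Lemma~\ref{lem:tilting}(3),
\[
\sum_{i\leq q-2}m_i\,\ch T(i)(\zeta)=\big(2\cos(\pi/q)\big)^N.
\]
The $q-1$ numbers $\ch T(i)(\zeta)$ in this sum are positive and do not depend on $N$. Hence $s_N^2/\lambda_q^N$ stays between two positive constants.

Let $\varepsilon\in\End_G(V^{\ot N})$ be the projection onto the summands with $i\leq q-2$. Every endomorphism $g$ is congruent to $\varepsilon g\varepsilon$ modulo $\cJ_r$. Therefore
\[
d_N(V)\leq b_N\leq s_N^2\max_{i,j\leq q-2}\dim\Hom_G(T(i),T(j)).
\]

The decomposition of $V^{\ot N}$ also provides a subalgebra $\prod_{i\leq q-2}M_{m_i}(\fie)$ of $\varepsilon\End_G(V^{\ot N})\varepsilon$, spanned by matrix units. By Lemma~\ref{lem:tilting}(2), $F(T(i))\neq0$ for $i\leq q-2$. So $F$ kills none of the simple factors of this subalgebra, and hence is injective on it. By (T3), the subalgebra consists of linear combinations of permutations. Thus
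\begin{equation}\label{eq:lower}
d_N(V)\geq\sum_{i\leq q-2}m_i^2\geq\frac{s_N^2}{q-1}.
\end{equation}
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\FF_q\subseteq\fie$, then $A=A_q$ has the required properties by Lemmas~\ref{lem:envelope} and~\ref{lem:cycles} and Proposition~\ref{pro:growth}.

For general $\fie$, construct $A_q$ over $\FF_q$, and let $A'$ be the same ring regarded as an $\FF_p$-algebra. By Lemma~\ref{lem:envelope}, $c_n(A')$ is the dimension of the $\FF_p$-span of the morphisms attached to the monomials, while $c_n(A_q)$ is the dimension of their $\FF_q$-span. So $c_n(A_q)\leq c_n(A')\leq r\,c_n(A_q)$. The space of multilinear identities commutes with extension of scalars. Hence we may take $A=\fie\ot_{\FF_p}A'$.
\end{proof}

\section{The proof of Theorem~\ref{thm:spectrum}}

In this section $p$ is odd. Codimensions do not change under extension of scalars, so we assume that $\fie$ is algebraically closed.

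A \emph{tensor ideal} in the category of tilting modules is a family of subspaces of the Hom spaces that is stable under composing and tensoring with arbitrary morphisms. We need the following classification, due to Coulembier \cite[Section 5.3]{Co}.
\begin{enumerate}[leftmargin=*,label=\rm{(T4)}]
\item The non-zero tensor ideals in the category of tilting modules for $\SL_2$ are exactly $\cJ_0\supsetneq\cJ_1\supsetneq\cJ_2\supsetneq\cdots$, where $\cJ_0$ consists of all morphisms.
\end{enumerate}

A multilinear polynomial is \emph{proper} if it is a linear combination of products of commutators of length at least two. Let $\gamma_m(A)$ be the dimension of the space of proper polynomials in $P_m$ modulo the identities of $A$, with $\gamma_0(A)=1$. The next lemma is well known, cf.\ \cite[Section 4.3]{Dr}. We include the proof because it is often stated in characteristic zero only.

\begin{lem}\label{lem:proper}
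Let $A\neq0$ be an algebra.
\begin{enumerate}[leftmargin=*,label=\rm{(\arabic*)}]
\item $c_N(A)=\sum_{m=0}^N\binom Nm\gamma_m(A)$.
\item Either $\exp(A)=1$ or $\liminf c_N(A)^{1/N}\geq2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By the Poincar\'e--Birkhoff--Witt theorem, each $f\in P_N$ is uniquely a sum $\sum_Sx_Sf_S$. Here $x_S$ is the increasing product of the variables in $S\subseteq\{1,\dots,N\}$, and $f_S$ is proper in the remaining variables. Suppose that some $f_S$ is not an identity of $A$, and take $S$ maximal with this property. Substituting $1$ for the variables in $S$ shows that $f$ is not an identity. This gives the formula.

(2) Consider a product of commutators of total degree $m\geq3$. If one factor has length at least three, the product arises from a proper polynomial of degree $m-1$ by substituting a commutator for a variable. Otherwise it is a multiple of a proper polynomial of degree $m-2$. So if $\gamma_m(A)=\gamma_{m+1}(A)=0$ for some $m\geq1$, then all later terms vanish. In that case $c_N(A)$ is a non-zero polynomial in $N$. If there is no such $m$, then (1) gives $c_N(A)\geq\min\big\{\binom Nm,\binom N{m+1}\big\}$ for $m=\lfloor N/2\rfloor$ and $N\geq2$.
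\end{proof}

Let $M=M_2(\fie)=\fie\oplus W$, where $W=\mathfrak{sl}_2(\fie)$. Both summands are tilting modules. We write $x^\circ$ for the traceless part of $x\in M$, and we set
\[
(x,y)=\tr(x^\circ y^\circ),\qquad \Delta(x,y,z)=([x,y],z).
\]
The form $(\,,)$ is invariant and non-degenerate on $W$, and $\Delta$ is alternating. The following identities hold in $M$:
\begin{align}
x^\circ y^\circ+y^\circ x^\circ&=(x,y),\label{eq:clifford}\\
[[x,y],z]&=2(y,z)x^\circ-2(x,z)y^\circ,\label{eq:double}\\
\Delta(a,b,c)\,z^\circ&=(z,a)[b,c]+(z,b)[c,a]+(z,c)[a,b],\label{eq:cramer}\\
4(x,y)[z,w]&=[[[z,x],y],w]+[z,[[w,x],y]]+[[[z,w],y],x].\label{eq:absorb}
\end{align}
The first is the Cayley--Hamilton identity, and it implies the second. The third is Cramer's rule in $W$. The fourth follows from the second and the third; identities of this kind go back to Razmyslov, see \cite{Ra}.

For a finite set $X$ of variables, put
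\[
\cM_X=\Hom_G(W^{\ot X},M),\qquad \cZ_X=\Hom_G(W^{\ot X},\fie)\subseteq\cM_X.
\]
We view the elements of $\cM_X$ as multilinear functions of matrices that depend only on the traceless parts of their arguments. We write $\cM_m$ for $\cM_X$ when $|X|=m$.

\emph{We only multiply functions in disjoint sets of variables}, and the same convention applies to substitutions. Ideals and submodules are families indexed by $X$ that are stable under renaming the variables. Thus $(\mathcal A\mathcal B)_X=\sum_{X=X'\sqcup X''}\mathcal A_{X'}\mathcal B_{X''}$. A \emph{Lie monomial} is a variable or an iterated commutator of distinct variables. Let $\fc$ be the ideal of $\cZ$ generated by the functions $\Delta(a,b,c)$ and $\Delta(a,b,[c,d])$, where $a,b,c,d$ are variables.

\begin{lem}\label{lem:invariants}
\begin{enumerate}[leftmargin=*,label=\rm{(\arabic*)}]
\item $\cZ$ is spanned by products of the functions $(x,y)$ and $\Delta(x,y,z)$. As a $\cZ$-module, $\cM$ is generated by $1$, $x^\circ$ and $[x,y]$.
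\item $\dim\cZ_X/\fc_X\leq1$ for all $X$.
\item For $s\in\cZ$, the function $s\cdot[z,w]$ is a linear combination of commutators $[u,v]$ of Lie monomials.
\item Let $\cN$ be the $\cZ$-span of the functions $[[u,v],w]$, where $u,v,w$ are Lie monomials. Then $\fc^5\cM\subseteq\cN+\cN\cN$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By (T3) and \eqref{eq:bend}, $\cM$ is spanned by the products of a word in the $x^\circ$ with traces of such words. Equation \eqref{eq:clifford} gives
\[
2x^\circ z^\circ=(x,z)+[x,z],\qquad 2[x,y]z^\circ=\Delta(x,y,z)+[[x,y],z].
\]
Both claims now follow from \eqref{eq:double}, by induction on the length of the words.

(2) By (1), $\cZ_X/\fc_X$ is spanned by the products of forms $(x,y)$ attached to the perfect matchings of $X$. By \eqref{eq:double}, we have $\Delta(a,b,[c,d])=2(b,c)(a,d)-2(a,c)(b,d)$. So all these products agree modulo $\fc$.

(3) By (1), $s$ is a linear combination of products of functions $(u,v)$ with $u,v$ Lie monomials. Apply \eqref{eq:absorb} once for each factor.

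(4) Let $u,v$ be Lie monomials. By \eqref{eq:cramer}, $\fc u^\circ$ lies in the $\cZ$-span of the commutators of Lie monomials. Taking the commutator with $v$ gives $\fc\,[u,v]\subseteq\cN$. Hence $\fc^2u^\circ\subseteq\cN$, which takes care of the generators $x^\circ$ and $[x,y]$ of $\cM$. By \eqref{eq:clifford}, each generator of $\fc$ has the form $[a,b]u^\circ+u^\circ[a,b]$ with $u$ a Lie monomial. So $\fc^5\cdot1\subseteq\cN\cN$.
\end{proof}

From now on, $A\neq0$ is an algebra satisfying the multilinear identities of $M$. Let $\cI_X$ be the space of those functions in $\cM_X$ that are induced by a multilinear identity of $A$. The family $\cI$ is stable under substituting Lie monomials for variables, and under multiplication by commutators of Lie monomials.

A proper polynomial induces a function in $\cM$. This function lies in $\cI$ if and only if the polynomial is an identity of $A$, since $A$ satisfies the multilinear identities of $M$. Thus
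\begin{equation}\label{eq:gamma}
\gamma_m(A)\leq\dim\cM_m/\cI_m.
\end{equation}
The next proposition says that $\cI$ is very close to a tensor ideal.

\begin{pro}\label{pro:ideal}
Assume that $\cI\neq0$. Then there is $r\geq0$ such that $\cI\subseteq\cJ_r$ and $\dim(\cM_m\cap\cJ_r)/\cI_m$ is bounded by a polynomial in $m$.
\end{pro}

\begin{proof}
Let $z,w,w'$ be new variables, and put
\[
\fa_X=\{s\in\cZ_X: s\cdot[[z,w],w']\in\cI\}.
\]
The family $\fa$ is stable under substituting Lie monomials for variables. By Lemma~\ref{lem:invariants}(3), it is an ideal of $\cZ$. It follows that $\fa\cN\subseteq\cI$ and $\fa\cN\cN\subseteq\cI$. Lemma~\ref{lem:invariants}(4) then gives
\begin{equation}\label{eq:first}
\fc^5\fa\cM\subseteq\cI.
\end{equation}

Next we choose $r$. Let $g\in\cI$, and write $g=g_0+g^\circ$ with $g_0\in\cZ$. By \eqref{eq:clifford},
\[
\big[g[z,w]+[z,w]g,\,w'\big]=2g_0\,[[z,w],w'].
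\]
The left side is induced by an identity of $A$, so $g_0\in\fa$. Substituting $g$ for $y$ in \eqref{eq:absorb} and taking the commutator with $w'$ shows in the same way that $(x,g^\circ)\in\fa$. As the form on $W$ is non-degenerate, $g$ lies in the tensor ideal generated by $\fa$.

This tensor ideal therefore contains $\cI$ and is non-zero. By (T4), it equals $\cJ_r$ for some $r\geq0$. Choose $f\in\fa$ with $f\notin\cJ_{r+1}$, and let $n$ be its number of variables. By (T4) again, $f$ alone generates $\cJ_r$.

Put $\cK_X=\cM_X\cap\cJ_r$. Using the form, regard $f$ as a morphism $\fie\to W^{\ot n}$. The morphisms $\psi\circ(\id\ot f)$ form a tensor ideal, and it is the one generated by $f$. Let $(e_\alpha)$ and $(e^\alpha)$ be dual bases of $W$. We conclude that $\cK_X$ consists of the functions
\begin{equation}\label{eq:contraction}
f*\psi=\sum_{\alpha_1,\dots,\alpha_n}f(e_{\alpha_1},\dots,e_{\alpha_n})\,\psi(X,e^{\alpha_1},\dots,e^{\alpha_n}),
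\end{equation}
where $\psi\in\cM_{X\sqcup\{y_1,\dots,y_n\}}$. We draw two conclusions from this description.

First, $\cK$ is generated as a $\cZ$-module by functions of at most $2n+2$ variables. Indeed, by Lemma~\ref{lem:invariants}(1) we may assume that $\psi$ is a product of factors $(\,,)$ and $\Delta$ and of one factor $1$, $x^\circ$ or $[x,y]$. This last factor and the factors containing some $y_j$ involve together at most $2n+2$ variables from $X$. The other factors can be pulled out of the sum in \eqref{eq:contraction}.

Second, $\fc^n\cK\subseteq\fa\cM$. To see this, rewrite \eqref{eq:cramer} as
\[
\Delta(a,b,c)\sum_\alpha e_\alpha\ot e^\alpha=a^\circ\ot[b,c]+b^\circ\ot[c,a]+c^\circ\ot[a,b].
\]
For Lie monomials $a_j,b_j,c_j$ we obtain
\[
\prod_{j=1}^n\Delta(a_j,b_j,c_j)\cdot(f*\psi)=\sum f(a_1',\dots,a_n')\,\psi\big(X,[b_1',c_1'],\dots,[b_n',c_n']\big),
\]
where each $(a_j',b_j',c_j')$ runs over the cyclic permutations of $(a_j,b_j,c_j)$. In each summand, the first factor lies in $\fa$ and the second in $\cM$.

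Together with \eqref{eq:first}, this gives $\fc^{n+5}\cK\subseteq\cI$. For $j<n+5$, the $\cZ$-module $\fc^j\cK$ is generated by functions of at most $d=4(n+4)+2n+2$ variables. The quotient $\fc^j\cK/\fc^{j+1}\cK$ is annihilated by $\fc$. By Lemma~\ref{lem:invariants}(2), its component in $m$ variables has dimension at most $\sum_{i\leq d}\binom mi\dim\cM_i$. Summing over $j<n+5$ bounds $\dim\cK_m/\cI_m$ by a polynomial in $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
If $\cI=0$, then $A$ and $M$ have the same proper multilinear identities. In this case $\exp(A)=4$ by Lemma~\ref{lem:proper}(1) and Remark~\ref{rem:M2}.

Otherwise, take $r$ as in Proposition~\ref{pro:ideal} and put $q=p^r$. We have $M^{\ot N}=\bigoplus_XW^{\ot X}$, where $X$ runs over the subsets of $\{1,\dots,N\}$. Using \eqref{eq:bend}, we get
\[
\sum_m\binom Nm\dim\cM_m/(\cM_m\cap\cJ_r)=\dim\Hom_G(M^{\ot N},M)/\cJ_r=b_{N+1}.
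\]
This number is zero if $r=0$. For $r\geq1$ it is $O(\lambda_q^N)$, by Proposition~\ref{pro:growth}. Lemma~\ref{lem:proper}(1), inequality \eqref{eq:gamma} and Proposition~\ref{pro:ideal} now give
\begin{equation}\label{eq:upper}
c_N(A)\leq b_{N+1}+O(N^d\,2^N)
\end{equation}
for some $d$.

Suppose that $q\in\{1,3\}$. Since $\lambda_3=1$, it follows from \eqref{eq:upper} that $\limsup c_N(A)^{1/N}\leq2$. By Lemma~\ref{lem:proper}(2), $\exp(A)$ exists and equals $1$ or $2$.

Suppose that $q\geq5$. Then $\lambda_q>2$, so \eqref{eq:upper} gives $\limsup c_N(A)^{1/N}\leq\lambda_q$. On the other hand, every proper multilinear identity of $A$ induces a morphism in $\cJ_r$. Such a morphism is killed by $F$, so the polynomial is an identity of $A_q$ by Lemma~\ref{lem:envelope}. Hence $\gamma_m(A)\geq\gamma_m(A_q)$ for all $m$, and $c_N(A)\geq c_N(A_q)$ by Lemma~\ref{lem:proper}(1). Since $\exp(A_q)=\lambda_q$, we conclude that $\exp(A)=\lambda_q$.

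Finally, the values $1$, $2$ and $4$ are attained over any field by the scalar, the upper triangular and the full $2\times2$ matrices. The remaining values are attained by Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:explicit}]
Let $A$ be the free algebra of countable rank of the variety. Over an infinite field of characteristic $p\geq5$, the first two identities form a basis of the identities of $M$, by \cite{Ko,CK}. So Theorem~\ref{thm:spectrum} applies to $A$. Let $g\in\cM_{p-1}$ be the function induced by the third identity.

The morphism $g$ factors through $W\ot\Sym^{p-2}W$. The module $\Sym^{p-2}W$ is a direct summand of $W^{\ot(p-2)}$, hence tilting. Its character is $[p][p-1]/[2]$, which vanishes at $e^{\pi\sqrt{-1}/p}$. By Lemma~\ref{lem:tilting} with $q=p$, all its indecomposable summands $T(i)$ have $i\geq p-1$. Thus $g\in\cJ_1$. So $A_p$ belongs to the variety, and $\exp(A)\geq\lambda_p$.

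Taking $y$ to be an off-diagonal matrix unit and all $x_i$ equal to $\operatorname{diag}(1,-1)$ shows that $g\neq0$. We claim that $g\notin\cJ_2$. Otherwise, by \eqref{eq:bend} and Lemma~\ref{lem:tilting}(3) with $q=p^2$, we would obtain a non-zero endomorphism of $V^{\ot p}$ that factors through a projective $\fie E$-module. Such an endomorphism lies in $\nu\cdot\End(V^{\ot p})$. But the weights of $\End(V^{\ot p})$ have absolute value at most $2p\leq p^2-2$, so this space is zero by Lemma~\ref{lem:tilting}(1).

Since $g\in\cI$, the integer $r$ of Proposition~\ref{pro:ideal} is at most $1$. Inequality \eqref{eq:upper} now gives $\exp(A)\leq\lambda_p$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAHLRV} N.~Andruskiewitsch, I.~Angiono, I.~Heckenberger, S.~Lentner, C.~Reiher and L.~Vendramin, \emph{Higher Fomin--Kirillov algebras are infinite-dimensional}, arXiv:2610.10144 (2026).

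\bibitem{BEO} D.~Benson, P.~Etingof and V.~Ostrik, \emph{New incompressible symmetric tensor categories in positive characteristic}, Duke Math. J. \textbf{172} (2023), 105--200.

\bibitem{BS} D.~Benson and P.~Symonds, \emph{The non-projective part of the tensor powers of a module}, J. Lond. Math. Soc. (2) \textbf{101} (2020), 828--856.

\bibitem{CK} J.~Colombo and P.~Koshlukov, \emph{Central polynomials in the matrix algebra of order two}, Linear Algebra Appl. \textbf{377} (2004), 53--67.

\bibitem{Co} K.~Coulembier, \emph{Tensor ideals, Deligne categories and invariant theory}, Selecta Math. (N.S.) \textbf{24} (2018), 4659--4710.

\bibitem{CEO} K.~Coulembier, P.~Etingof and V.~Ostrik, \emph{On Frobenius exact symmetric tensor categories}, Ann. of Math. (2) \textbf{197} (2023), 1235--1279.

\bibitem{CF} K.~Coulembier and J.~Flake, \emph{Towards higher Frobenius functors for symmetric tensor categories}, Selecta Math. (N.S.) \textbf{32} (2026), Paper No.~98.

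\bibitem{DES} A.~Daza-Garc\'ia, A.~Elduque and U.~Sayin, \emph{From octonions to composition superalgebras via tensor categories}, Rev. Mat. Iberoam. \textbf{40} (2024).

\bibitem{DP} C.~De Concini and C.~Procesi, \emph{A characteristic free approach to invariant theory}, Adv. Math. \textbf{21} (1976), 330--354.

\bibitem{Dr} V.~Drensky, \emph{Free algebras and PI-algebras}, Springer, Singapore, 2000.

\bibitem{EO} P.~Etingof and V.~Ostrik, \emph{On semisimplification of tensor categories}, in: Representation theory and algebraic geometry, Trends Math., Birkh\"auser, Cham, 2022, 3--35.

\bibitem{GZ1} A.~Giambruno and M.~Zaicev, \emph{On codimension growth of finitely generated associative algebras}, Adv. Math. \textbf{140} (1998), 145--155.

\bibitem{GZ2} A.~Giambruno and M.~Zaicev, \emph{Exponential codimension growth of PI algebras: an exact estimate}, Adv. Math. \textbf{142} (1999), 221--243.

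\bibitem{GJ} A.~Gordienko and G.~Janssens, \emph{$\mathbb{Z}S_n$-modules and polynomial identities with integer coefficients}, Internat. J. Algebra Comput. \textbf{23} (2013), 1925--1943.

\bibitem{Ja} J.~C.~Jantzen, \emph{Representations of algebraic groups}, second edition, Math. Surveys Monogr. 107, Amer. Math. Soc., Providence, RI, 2003.

\bibitem{Ka} A.~S.~Kannan, \emph{New constructions of exceptional simple Lie superalgebras with low characteristic using tensor categories}, Transform. Groups \textbf{29} (2024).

\bibitem{Ke} A.~Kemer, \emph{Multilinear components of the prime subvarieties of the variety $\mathrm{Var}(M_2(F))$}, Algebr. Represent. Theory \textbf{4} (2001), 87--104.

\bibitem{Ko} P.~Koshlukov, \emph{Basis of the identities of the matrix algebra of order two over a field of characteristic $p\neq2$}, J. Algebra \textbf{241} (2001), 410--434.

\bibitem{Ra} Yu.~P.~Razmyslov, \emph{Identities of algebras and their representations}, Transl. Math. Monogr. 138, Amer. Math. Soc., Providence, RI, 1994.

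\bibitem{Re} A.~Regev, \emph{Existence of identities in $A\otimes B$}, Israel J. Math. \textbf{11} (1972), 131--152.

\bibitem{ZM} M.~V.~Zaicev and S.~P.~Mishchenko, \emph{An example of a variety of Lie algebras with a fractional exponent}, J. Math. Sci. (New York) \textbf{93} (1999), 977--982.

\end{thebibliography}

\end{document}
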